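\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theorembodyfont{\upshape}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}{Example}
\newtheorem{rmk}{Remark}
\newenvironment{pf}{\begin{trivlist}\item[]{\sc Proof.}}{\nolinebreak $\Box$ \end{trivlist}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\title{The Multivariable Strong Monodromy Conjecture for Nondegenerate Tuples}
\author{Claude}
\date{Autonomous unpublished manuscript}
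\begin{document}
\sloppy \maketitle

\begin{abstract}
We attach a simplicial fan to each candidate polar hyperplane of the multivariable motivic zeta function of a Newton nondegenerate tuple of polynomials. Using a twisted de Rham complex on its toric variety, we show that the hyperplane either lies in the zero locus of the Bernstein-Sato ideal or is not a pole. This proves Budur's multivariable strong monodromy conjecture for the local zeta functions of such tuples, for any number of functions and of variables.
\end{abstract}

\section{Introduction}

Igusa zeta functions of several polynomials $F=(f_1,\ldots,f_r)$ were studied by Loeser [13], and the Bernstein-Sato ideal $B_F\subset\CC[s_1,\ldots,s_r]$ by Sabbah [17]. The multivariable strong monodromy conjecture predicts that every polar hyperplane of the zeta function lies in the zero locus of $B_F$. It was stated for the topological zeta function by Budur [2, Conjecture 1.17]. Tan [18] proved it for plane curves, and hyperplane arrangements were treated by Davis and Yang [5]. Here we prove it for Newton nondegenerate tuples.

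Earlier work on the nondegenerate case concerns $r=1$. Loeser [14] obtained roots of the Bernstein-Sato polynomial under nonresonance hypotheses. The weaker statement about monodromy eigenvalues was proved in three variables in [12],[1],[16], and for simplicial Newton polyhedra by Larson, Payne and Stapledon [11]. See [9] for four variables. The product $f_1\cdots f_r$ of a nondegenerate tuple is in general degenerate, and for $r>1$ one has to find a whole hyperplane in the zero locus of $B_F$.

A small example shows the main difficulty. The Newton polygons of $F=(x,x+y)$ give the candidate hyperplane $s_1+s_2+2=0$. But $B_F$ is generated by $(s_1+1)(s_2+1)$, so this candidate has to cancel in the zeta function. For $F=(x,x+y,y)$ the same edge gives $s_1+s_2+s_3+2=0$, which is a pole. In higher dimension the faces which cancel are hard to list, see [9],[11]. We replace such a list by a single test.

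Let $\Bbbk$ be a subfield of $\CC$, and let $f_j=\sum_v c_{j,v}x^v\in\Bbbk[x_1,\ldots,x_n]$ be nonzero with $f_j(0)=0$. For $a\in\RR^n_{\geq0}$ put
$$N_j(a)=\min\{v\cdot a: c_{j,v}\neq0\},\qquad f_{j,a}=\sum_{v\cdot a=N_j(a)}c_{j,v}x^v,$$
and $N(a)=(N_1(a),\ldots,N_r(a))$. The tuple $F$ is \emph{nondegenerate} if for all $a\in\RR^n_{>0}$ and $y\in(\CC^\times)^n$, those $f_{j,a}$ which vanish at $y$ have linearly independent differentials at $y$. This holds for general coefficients, whatever the Newton polyhedra are.

Let $\cR$ be the Grothendieck ring of $\Bbbk$-varieties with $\LL=[\mathbb{A}^1]$ and all $\LL^k-1$, $k\geq1$, inverted. Let $\mu$ be the motivic measure of total mass $1$ on the arcs in $\mathbb{A}^n$. The local motivic zeta function is
$$Z_F(T)=\sum_{m\in\NN^r}\mu\{\gamma:\gamma(0)=0,\ \mathrm{ord}\,f_j(\gamma)=m_j\text{ for all }j\}\,T^m\in\cR[[T_1,\ldots,T_r]].$$
Let $\cO=\CC\{x_1,\ldots,x_n\}$, let $\mathcal{D}$ be its ring of differential operators, and write $f^s=\prod f_j^{s_j}$. For a nonempty $J\subset\{1,\ldots,r\}$ consider the ideals
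$$B_F=\{b\in\CC[s]: bf^s\in\mathcal{D}[s]f_1\cdots f_rf^s\},\qquad
B_F^J=\Big\{b\in\CC[s]: bf^s\in\sum_{j\in J}\mathcal{D}[s]f_jf^s\Big\}.$$
Clearly $B_F\subset B_F^J$. Our result holds for these larger ideals.

\begin{thm}\label{main}
Let $F$ be nondegenerate. Then $Z_F(T)$ is the quotient of a polynomial in $\cR[T]$ by a product of factors $1-\LL^{-\nu}T^{\lambda}$, with $\nu\geq1$ and $0\neq\lambda\in\NN^r$, each of which has the following property: for $J=\{j:\lambda_j>0\}$, the form $\lambda\cdot s+\nu$ divides every element of $B_F^J$. In particular the hyperplane $\lambda\cdot s+\nu=0$ lies in the zero locus of $B_F$.
\end{thm}

For the proof we fix a candidate hyperplane and build a toric variety on which $W=\sum z_jf_j$ is regular. We use logarithmic vector fields along all toric divisors except those of the coordinates $x_i$. The test is whether $W$ has a critical point, in this sense, on a divisor belonging to the candidate. If not, the terms of $Z_F$ with this pole cancel in pairs. If so, a vanishing theorem shows that the volume form survives in a twisted de Rham complex, and this gives the divisibility. The idea of getting roots from a vanishing theorem comes from Esnault and Viehweg [8] and Loeser [14]. The cancellation in pairs extends the cancellation for $B_1$-faces in [12],[1],[11], and fans were modified to remove such faces in [11],[16].

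Section 2 constructs the fan and states the test. Section 3 proves the cancellation. Section 4 proves the divisibility and Theorem \ref{main}. Section 5 gives some explicit hyperplanes, and Section 6 treats the topological and $p$-adic zeta functions.

Throughout, $F$ is nondegenerate and $d=n+r$. We write $|a|$ for the sum of the entries of a vector $a$, even if some are negative, and $\one=(1,\ldots,1)$. The notation $a>0$ means that all entries are positive.

\section{The Extended Fan of a Linear Form.}

In this section we fix a form $\ell=\lambda\cdot s+\nu$ with $\nu\geq1$ and $0\neq\lambda\in\NN^r$, and construct its toric variety. We refer to [4] for toric geometry.

Let $\TT$ be the torus with coordinates $x_1,\ldots,x_n,z_1,\ldots,z_r$. We write its characters as $\chi^w=x^vz^h$ with $w=(v,h)$, and its cocharacters as $u=(a,m)$, with the pairing
$$\langle w,u\rangle=v\cdot a-h\cdot m.$$
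Put $W=\sum_jz_jf_j$ and $t=(z_1\cdots z_r)^{-1}$, and consider the rational polyhedral cones
$$C=\{(a,m): a\geq0,\ m_j\leq N_j(a)\text{ for all }j\},\qquad \sigma=C\cap\{|m|\geq0\}.$$
Both are strongly convex of dimension $d$. The dual cone $\sigma^\vee$ is generated by the exponents of the $x_i$, of the terms of $W$, and of $t$. For $u=(a,m)\in C$ let $W_u$ be the sum of the terms of $W$ whose exponents vanish on $u$. Thus
\begin{equation}\label{Wu}
W_u=\sum_{j:\,m_j=N_j(a)}z_jf_{j,a}.
\end{equation}
The vectors $b_i=(e_i,0)$, $1\leq i\leq n$, lie in $\sigma$. Let $\mathcal{P}$ be the set of primitive generators of extremal rays of $\sigma$ which are different from all $b_i$.

\begin{lem}\label{rays}
Each $\rho=(a,m)\in\mathcal{P}$ is of one of two types. Either $|m|>0$ and $m=N(a)$, and we call $\rho$ vertical; or $|m|=0$ and $m\neq0$, and we call $\rho$ horizontal.
\end{lem}
\begin{pf}
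A nonzero vector of $\sigma$ has $a\neq0$. If $|m|>0$ and $m_j<N_j(a)$, then $(a,m\pm\eta e_j)\in\sigma$ for small $\eta$, so $\rho$ is not extremal. If $m=0$, then $\rho=\sum a_ib_i$, which is primitive and extremal only if it is one of the $b_i$.
\end{pf}

Call $\rho=(a,m)\in\mathcal{P}$ \emph{marked} if $m\cdot s+|a|$ is proportional to $\ell$. Marked vectors are vertical. Choose $\delta>0$ with $\delta|m|<1$ for all $(a,m)\in\mathcal{P}$. For $\rho=(a,m)\in\mathcal{P}$ choose general rational numbers $\epsilon_\rho$ with
\begin{equation}\label{eps}
0<\epsilon_\rho<\delta|m|\ \text{ if $\rho$ is marked},\qquad \delta|m|<\epsilon_\rho<1\ \text{ otherwise}.
\end{equation}

\begin{defn}
Let $\Sigma$ be the normal fan of the polyhedron
$$Q=\{w\in\RR^d:\ \langle w,b_i\rangle\geq1\ (1\leq i\leq n),\quad\langle w,\rho\rangle\geq\epsilon_\rho\ (\rho\in\mathcal{P})\},$$
and let $X$ be the complex toric variety of $\Sigma$.
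\end{defn}

The $b_i$ are linearly independent and the $\epsilon_\rho$ are general. Hence the inequalities which are equalities at a given point of $Q$ have linearly independent normals. So $\Sigma$ is simplicial. Its support is $\sigma$, and its rays are generated by all $\rho\in\mathcal{P}$ and by some of the $b_i$. We identify rays with their primitive generators. The variety $X$ is proper over $U=\mathrm{Spec}\,S$, where $S=\CC[\sigma^\vee\cap\ZZ^d]$. Let $o$ be the torus fixed point of $U$.

Let $D_\rho$ be the divisor of $\rho\in\mathcal{P}$. Let $H_i$ be the divisor of $b_i$ if $b_i$ is a ray of $\Sigma$, and $H_i=0$ otherwise. (Vectors which need not be rays are carried along in the same way in the extended stacky fans of [10].) For $I\subset\{1,\ldots,d\}$ put
$$H_I=\sum_{i\in I,\ i\leq n}H_i,\qquad E=\sum_{\rho\text{ marked}}D_\rho,\qquad Y=\mathrm{div}(t).$$
The divisor $Y$ is effective, its components are the vertical $D_\rho$, and $E\leq Y$.

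\begin{prop}\label{depth}
Let $G=-E$, or $G=kY$ with $k\in\ZZ$. For every $I$, the local cohomology at $o$ of the complex of $S$-modules $R\Gamma(X,\cO_X(G+H_I))$ vanishes in degrees different from $d$.
\end{prop}
\begin{pf}
Since $Y$ is principal, we may assume that $G=0$ or $G=-E$. Since $\Sigma$ is simplicial, the sheaves of invariant Weil divisors on $X$ are Cohen-Macaulay. By Grothendieck duality for $X\to U$ and local duality, it is enough to prove that
$$H^q(X,\cO_X(K_X-G-H_I))=0\quad\text{for }q>0.$$
This is a vanishing of the type found in [15], and we prove it directly. Let $-c_u$ be the coefficient of $K_X-G-H_I$ at the ray $u$. Then $c_{b_i}=2$ for $i\in I$, and $c_\rho=0$ if $G=-E$ and $\rho$ is marked. In all other cases $c_u=1$.

The function $\min_{w\in Q}\langle w,\cdot\rangle$ is strictly concave with respect to $\Sigma$. It takes the value $1$ on the rays $b_i$, and $\epsilon_\rho$ on $\rho$. Increase its values slightly on the rays $b_i$ with $i\in I$. If $G=-E$, also subtract the linear function $\delta|m|$. We get a concave function $\phi$ on $\sigma$ which is linear on the cones of $\Sigma$. By (\ref{eps}), $\lceil\phi(u)\rceil=c_u$ for all rays $u$.

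By [4, Theorem 9.1.3], the part of $H^q$ of weight $w$ is $\widetilde{H}^{q-1}$ of the full subcomplex of $\Sigma$ on the rays with $\langle w,u\rangle<c_u$. As $\langle w,u\rangle$ is an integer, these are the rays with $\langle w,u\rangle<\phi(u)$. Shrinking the coordinates along all other rays to zero shows that this subcomplex is homotopy equivalent to $\{u\in\sigma:\langle w,u\rangle<\phi(u)\}$. This set is convex or empty, so the vanishing follows.
\end{pf}

Put $\omega=(0,-\one)$. Then $\langle w,\omega\rangle=1$ for every exponent $w$ of $W$.

\begin{defn}\label{critical}
A cone $\kappa\in\Sigma$ is \emph{balanced} if $\omega$ lies in its linear span and $a>0$ on its relative interior $\kappa^\circ$. If $b_i$ is a ray of $\kappa$, let $W_{\kappa,i}$ be the sum of the terms of $W$ whose exponents take the value $1$ on $b_i$ and $0$ on all other rays of $\kappa$. We call $\ell$ \emph{critical} if there is a balanced cone $\kappa$ with a marked ray, and a point $y\in\TT(\CC)$, such that
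$$W_{\kappa,i}(y)=0\quad\text{for all rays $b_i$ of $\kappa$}.$$
\end{defn}

\begin{rmk}
We fix one fan $\Sigma$ for each $\ell$, and the definition refers to this fan. We shall not need to compare different choices.
\end{rmk}

\section{The Motivic Zeta Function.}

In this section we show that a form $\ell$ which is not critical gives no pole.

The binomials $1-\LL^{-k}T^m$, with $k\in\ZZ$ and $0\neq m\in\ZZ^r$, are nonzerodivisors in $\cR[T^{\pm1}]$. Let $\mathcal{F}$ be the ring obtained by inverting all of them. Such a binomial is an \emph{$\ell$-factor} if $m\cdot s+k$ is proportional to $\ell$. An element of $\mathcal{F}$ is \emph{regular along $\ell$} if it can be written with no $\ell$-factor in the denominator.

For a rational polyhedral cone $\tau\subset C$, the rational generating function of the lattice points of $\tau^\circ$ specializes to an element
$$G_\tau=\sum_{(a,m)\in\tau^\circ\cap\ZZ^d}\LL^{-|a|}T^m\in\mathcal{F}.$$
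It is additive under subdivisions. If $\tau$ is simplicial, it has denominator $\prod(1-\LL^{-|a|}T^m)$, taken over the rays of $\tau$. The factors with $m=0$ are units of $\cR$. All sums over lattice points below are meant in this sense.

Let $\Delta$ be the normal fan of the sum of the Newton polyhedra of the $f_j$. On the relative interior of a cone of $\Delta$, the map $N$ is linear and the $f_{j,a}$ do not depend on $a$. Let $X_{a,J}\subset\mathbb{G}_m^n$ be the locus where $f_{j,a}$ vanishes exactly for $j\in J$. The next formula is standard; compare [6].

\begin{lem}\label{standard}
We have
$$Z_F(T)=\LL^{-n}\sum_{a\in\ZZ^n_{>0}}\LL^{-|a|}T^{N(a)}\sum_{J}[X_{a,J}]\prod_{j\in J}\frac{(\LL-1)T_j}{\LL-T_j}.$$
\end{lem}
\begin{pf}
Let $\pi$ be the parameter of the arcs. Write $x_i=\pi^{a_i}y_i$ with $y_i$ invertible, so that $\pi^{-N_j(a)}f_j\equiv f_{j,a}(y)$ modulo $\pi$. Suppose that $y(0)\in X_{a,J}$. For $j\notin J$ the order of $f_j$ is $N_j(a)$. By nondegeneracy, the functions $\pi^{-N_j(a)}f_j$ with $j\in J$ define a smooth map near $y(0)$. So the arcs on which they have given orders $k_j\geq1$ have measure
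$$\LL^{-n-|a|}[X_{a,J}]\prod_{j\in J}(\LL-1)\LL^{-k_j}.$$
Now sum over $k_j$, $J$ and $a$. A coefficient of $Z_F$ depends only on jets of bounded order. So for large $a_i$ the sum over $a_i$ is a geometric series, whose sum in $\cR$ is the measure of the corresponding cylinder.
\end{pf}

Triangulate $\Delta$ without new rays. Then Lemma \ref{standard} writes $Z_F$ as a polynomial divided by a product of $\ell$-factors $1-\LL^{-\nu}T^\lambda$, where $\ell$ runs over the following \emph{candidates}:
\begin{itemize}
\item[(i)] $N(a)\cdot s+|a|$, where $a$ is a ray of $\Delta$ with $N(a)\neq0$;
\item[(ii)] $s_j+1$, where $f_j$ is not a monomial times a unit of $\cO$.
\end{itemize}
For a regular function $g$ on a variety $V$ put
$$\cE(V,g)=\frac{\LL\,[V\cap\{g=0\}]-[V]}{\LL-1}\in\cR.$$
This is additive in $V$. It plays the role of an exponential sum.

\begin{lem}\label{osc}
In $\mathcal{F}$ we have
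$$Z_F(T)=\LL^{-n}\prod_{j=1}^r\frac{T_j-1}{\LL-T_j}\ \sum_{\substack{u=(a,m)\in C\cap\ZZ^d\\ a>0}}\cE(\TT,W_u)\,\LL^{-|a|}T^m.$$
\end{lem}
\begin{pf}
Over $X_{a,J}$ we can rescale the $z_j$ so that (\ref{Wu}) becomes a sum of $p$ coordinates, where $p$ is the number of $j\notin J$ with $m_j=N_j(a)$. The class of $\{z_1+\cdots+z_p=0\}$ in $\mathbb{G}_m^p$ is $\LL^{-1}((\LL-1)^p+(-1)^p(\LL-1))$. Hence
$$\cE(\TT,W_u)=\sum_J[X_{a,J}](-1)^p(\LL-1)^{r-p}.$$
For fixed $a$ and $J$, the sum over $m$ is a product of sums over $m_j\leq N_j(a)$. These are equal to
$$T_j^{N_j(a)}\frac{\LL-T_j}{T_j-1}\quad(j\notin J),\qquad T_j^{N_j(a)}\frac{(\LL-1)T_j}{T_j-1}\quad(j\in J).$$
Comparing with Lemma \ref{standard} gives the formula.
\end{pf}

\begin{prop}\label{cancel}
If $\ell$ is not critical and is not proportional to any $s_j+1$, then $Z_F$ is regular along $\ell$.
\end{prop}
\begin{pf}
It is enough to treat the sum in Lemma \ref{osc}. A vector $(a,m)$ with $a\geq0$ and $|m|\leq0$ does not give an $\ell$-factor, since $\nu>0$ and $|\lambda|>0$. Triangulating $C\cap\{|m|\leq0\}$, we see that this part of the sum is regular along $\ell$. What remains is
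\begin{equation}\label{rest}
\sum_\tau\cE(\TT,W_\tau)\,G_\tau,
\end{equation}
where $\tau$ runs over the cones of $\Sigma$ with $a>0$ and $|m|>0$ on $\tau^\circ$, and $W_\tau=W_u$ for $u\in\tau^\circ$.

For a balanced cone $\kappa$ write $\omega=\sum\omega_uu$, summed over the rays of $\kappa$. Let $\kappa^-$ be the face spanned by the rays with $\omega_u\leq0$. We claim that the intervals $\{\tau:\kappa^-\subset\tau\subset\kappa\}$ partition the cones in (\ref{rest}). Indeed, let $\tau$ occur in (\ref{rest}) and let $u\in\tau^\circ$. For small $\eta>0$ the point $u+\eta\omega$ lies in $\sigma$, and so in $\kappa^\circ$ for a single cone $\kappa$. This cone is balanced. For a balanced cone, the condition that $u+\eta\omega\in\kappa^\circ$ for all small $\eta>0$ is equivalent to $\kappa^-\subset\tau\subset\kappa$. Conversely, let $\tau$ lie in such an interval. Adding $\omega$ does not change $a$ and decreases $|m|$, so $a>0$ and $|m|>0$ on $\tau^\circ$. This proves the claim.

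If $\kappa$ has no marked ray, its interval contributes a term which is regular along $\ell$. Suppose that $\kappa$ has a marked ray. We show that its interval contributes zero. As $\ell$ is not critical, $\TT$ is the disjoint union of the sets
$$V_i=\{W_{\kappa,i}\neq0,\ \ W_{\kappa,i'}=0\text{ for }i'<i\},$$
where $b_i$ and $b_{i'}$ run over rays of $\kappa$. Fix $i$ with $V_i\neq\emptyset$, and let $w_0$ be an exponent of $W_{\kappa,i}$. Then $\omega_{b_i}=\langle w_0,\omega\rangle=1$. So the interval is a disjoint union of pairs $\tau,\tau'$, where $b_i$ is not a ray of $\tau$ and $\tau'=\tau+\RR_{\geq0}b_i$.

The integral form $w_0$ vanishes on $\tau$ and is $1$ on $b_i$. Hence the lattice points of $\tau'^\circ$ are the points $u+kb_i$, with $u$ a lattice point of $\tau^\circ$ and $k\geq1$ an integer. So
\begin{equation}\label{G}
G_{\tau'}=G_\tau/(\LL-1).
\end{equation}
Let $w$ be an exponent of $W_\tau$. Then $1=\sum\omega_u\langle w,u\rangle$, summed over the rays of $\kappa$ outside $\tau$, and for these rays $\omega_u>0$ and $\langle w,u\rangle\geq0$. So if $\langle w,b_i\rangle\neq0$, then $w$ is an exponent of $W_{\kappa,i}$. It follows that
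$$W_\tau=W_{\tau'}+W_{\kappa,i}.$$
The polynomials $W_{\tau'}$, $W_{\kappa,i}/x_i$ and $W_{\kappa,i'}$ for $i'\neq i$ do not involve $x_i$. Thus $V_i=V'\times\mathbb{G}_m$, with coordinate $x_i$ on the last factor. Let $V'_0$ be the zero locus of $W_{\tau'}$ in $V'$. Solving for $x_i$ gives $V_i\cap\{W_\tau=0\}\cong V'\setminus V'_0$. Therefore
$$\cE(V_i,W_\tau)=\frac{[V']-\LL[V'_0]}{\LL-1},\qquad \cE(V_i,W_{\tau'})=\LL[V'_0]-[V'].$$
By (\ref{G}), $\cE(V_i,W_\tau)G_\tau+\cE(V_i,W_{\tau'})G_{\tau'}=0$. Summing over the pairs and then over $i$ gives zero.
\end{pf}

Since $\cR$ need not be a domain, we check that factors can be removed one hyperplane at a time.

\begin{lem}\label{remove}
Let $P\in\cR[T^{\pm1}]$. Let $\beta$ be a product of $\ell$-factors and $\beta'$ a product of other binomials. If $P/(\beta\beta')$ is regular along $\ell$, then $\beta$ divides $P$ in $\cR[T^{\pm1}]$.
\end{lem}
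\begin{pf}
It is enough to show that a binomial $1-A'$ which is not an $\ell$-factor is a nonzerodivisor modulo any $\ell$-factor $1-A$. Let $A'=\LL^{-k}T^m$. If $m$ is not proportional to $\lambda$, grade the quotient ring by a linear form which vanishes on $\lambda$ but not on $m$. Then $A'$ is homogeneous of nonzero degree, so $1-A'$ is a nonzerodivisor. If $m$ is proportional to $\lambda$, then $A'^q=A^p\LL^c$ for integers $p$, $q>0$ and $c\neq0$. Then modulo $1-A$, the element $1-A'$ divides the unit $1-\LL^c$.
\end{pf}

\section{The Bernstein-Sato Ideal.}

In this section we show that a critical form $\ell$ divides the Bernstein-Sato ideal.

\subsection{The Twisted de Rham Complex.}

Introduce variables $\xi_1,\ldots,\xi_n$. Put $\theta_i=x_i\partial/\partial x_i$ and $\theta_{n+j}=z_j\partial/\partial z_j$. On $\cO[x^{-1},z^{\pm1},\xi,s]$ consider the multiplication operators
$$\varphi_i=\theta_i(W)+x_i\xi_i,\qquad\varphi_{n+j}=z_jf_j-s_j,$$
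and the differential operators
$$\nabla_i=\theta_i+1+\varphi_i,\qquad\nabla_{n+j}=\theta_{n+j}+\varphi_{n+j}.$$
The $\nabla_l$, $1\leq l\leq d$, commute, as they are the conjugates of the $\theta_l$ by $x_1\cdots x_nz^{-s}e^{W+\xi\cdot x}$.

Let $G=\sum_{\rho\in\mathcal{P}}g_\rho D_\rho$ be an integral divisor. For the affine chart $U_\tau$ of a cone $\tau\in\Sigma$, consider the Koszul complex whose term in degree $-p$ is
\begin{equation}\label{koszul}
\bigoplus_{I\subset\{1,\ldots,d\},\ \#I=p}\cO[\xi,s]\otimes_{\CC[x]}\Gamma(U_\tau,\cO_X(G+H_I))\cdot\vartheta_I.
\end{equation}
Here the $\vartheta_I$ form the basis of the exterior algebra on $\vartheta_1,\ldots,\vartheta_d$. The differential is $\sum\nabla_l\iota_l$, where $\iota_l$ is the contraction with $\iota_l\vartheta_k=\delta_{lk}$. It is well defined. Indeed, the $\varphi_l$ are regular on $X$. If $H_i\neq0$, then $\varphi_i$ vanishes along $H_i$, and $\theta_i+1$ kills the monomials with a simple pole along $H_i$.

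\begin{defn}
Let $\cC(G)$ be the total \v{C}ech complex of the complexes (\ref{koszul}) for the cover of $X$ by the charts of the maximal cones. Let $\overline{\cC}(G)$ be defined in the same way, with $\varphi_l$ in place of $\nabla_l$. Put
$$\cQ_E=\cC(0)/\cC(-E),\qquad\cQ_k=\cC(kY)/\cC((k-1)Y),$$
and define $\overline{\cQ}_E$ and $\overline{\cQ}_k$ similarly.
\end{defn}

The complexes $\cC(G)$ are linear over $\CC[s]$. The complexes $\overline{\cC}(G)$ are linear over the noetherian ring $A=\cO[\xi,s]\otimes_{\CC[x]}S$. A global section of the degree $0$ term of (\ref{koszul}) is a cocycle. In particular we have the class $[1]$, which stands for the volume form.

\begin{lem}\label{residue}
Let $\rho=(a,m)\in\mathcal{P}$. Multiplication by $m\cdot s+|a|-g_\rho$ is homotopic to zero on $\cC(G)/\cC(G-D_\rho)$.
\end{lem}
\begin{pf}
Put $\theta_\rho=\sum a_i\theta_i-\sum m_j\theta_{n+j}$, so that $\theta_\rho\chi^w=\langle w,\rho\rangle\chi^w$. Exterior product with $\sum a_i\vartheta_i-\sum m_j\vartheta_{n+j}$ preserves both complexes. It is a homotopy from zero to
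$$\sum a_i\nabla_i-\sum m_j\nabla_{n+j}=\theta_\rho+|a|+m\cdot s+\theta_\rho(W+\xi\cdot x).$$
The derivation $\theta_\rho$ sends regular functions, including those in $\cO$, to functions vanishing on $D_\rho$. So on the quotient the last term is zero, and $\theta_\rho$ acts as $-g_\rho$.
\end{pf}

Let $\Lambda\subset U\times\CC^n_\xi\times\CC^r_s$ be the zero set of $t,\varphi_1,\ldots,\varphi_d$. For a vertical $\rho$, let $\Lambda_\rho$ be its part over the toric divisor of $\rho$ in $U$. Thus $\Lambda$ is the union of the $\Lambda_\rho$. In the next lemma, dimensions of subsets of $\Lambda$ are taken at the point $(o,0,0)$.

\begin{lem}\label{dimension}
Let $\rho=(a,m)$ be vertical and let $V\subset\CC^r$ be Zariski closed. Then
$$\dim(\Lambda_\rho\cap\{s\in V\})\leq n+\dim(V\cap\{m\cdot s=0\}).$$
In particular $\dim\Lambda\leq d-1$.
\end{lem}
\begin{pf}
On the divisor of $\rho$ we have $\sum a_i\varphi_i-\sum m_j\varphi_{n+j}=m\cdot s$. So $m\cdot s=0$ on $\Lambda_\rho$. It is therefore enough to show that $\Lambda_0=\Lambda\cap\{s=0\}$ has dimension at most $n$.

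Consider the projection $(x,\xi):\Lambda_0\to\CC^{2n}$. A point of its fibre over $0$ lies in a torus orbit of $U$ on which $x=0$ and $t=0$, and it is a critical point of $W$ on this orbit. Let $u=(a',m')$ be in the relative interior of the corresponding face of $\sigma$. Then $a'>0$, and $W_u$ has a critical point on $\TT$. At such a point, the $f_{j,a'}$ occurring in (\ref{Wu}) vanish and $\sum z_j\,df_{j,a'}=0$. By nondegeneracy no $f_{j,a'}$ occurs. So all generators of $\sigma^\vee$ are positive on $u$, and the orbit is $o$. Thus the projection is quasi-finite near $(o,0,0)$.

Over any torus orbit of $U$, the equations of $\Lambda_0$ say that $dW+\sum\xi_idx_i$ vanishes on the tangent space of the orbit. So $\sum d\xi_i\wedge dx_i$ pulls back to zero on a dense smooth open subset of each component of $\Lambda_0$. The image of each component in $\CC^{2n}$ is therefore isotropic, and has dimension at most $n$. Together with quasi-finiteness, this gives $\dim\Lambda_0\leq n$.
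\end{pf}

Give $z_j$, $\xi_i$, $s_j$ and $\vartheta_l$ weight $1$, and give $\cO$ weight $0$. The differential of $\overline{\cC}(G)$ preserves the weight. The differential of $\cC(G)$ differs from it by a map which lowers the weight by one.

\begin{prop}\label{vanishing}
Let $\cQ$ be $\cQ_E$ or one of the $\cQ_k$.
\begin{itemize}
\item[(a)] $H^q(\overline{\cQ})=0$ and $H^q(\cQ)=0$ for $q<0$.
\item[(b)] If $\beta\in\CC[s]$ kills a nonzero element of $H^0(\overline{\cQ}_E)$, then $\lambda\cdot s$ divides $\beta$.
\item[(c)] If $\beta\in\CC[s]$ kills $[1]$ in $H^0(\cQ_E)$, then its homogeneous part of top degree kills $[1]$ in $H^0(\overline{\cQ}_E)$.
\end{itemize}
\end{prop}
\begin{pf}
Let $\mathfrak{m}\subset A$ be the maximal ideal of $(o,0,0)$. Every monomial of $S$ has a power which is a product of the $x_i$, the monomials of $W$, and $t$. This has two consequences. First, $A/tA$ is finite over a ring with nonnegative weights, so the weights of a finitely generated graded $A/tA$-module are bounded below. Second, the reduction of $A/tA$ has nonnegative weights, and its part of weight $0$ is a quotient of the local ring $\cO$. So every homogeneous prime containing $t$ lies in $\mathfrak{m}$.

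The complex $\overline{\cQ}$ is killed by $t$, and its cohomology is finitely generated because $X\to U$ is proper. Exterior product with $\vartheta_l$ shows that $\varphi_l$ kills this cohomology. Hence it is supported on $\Lambda$. For $\overline{\cQ}_E$ it is supported on the $\Lambda_\rho$ with $\rho$ marked.

Recall that the depth of a complex over a local ring is the lowest degree of its local cohomology. Let $G$ be $-E$ or a multiple of $Y$. By Proposition \ref{depth}, and since we have added the $d$ variables $\xi,s$, the \v{C}ech complex of each summand of (\ref{koszul}) has depth at least $2d$ at $\mathfrak{m}$. The Koszul degrees lie between $-d$ and $0$. So $\overline{\cC}(G)_{\mathfrak m}$ has depth at least $d$, and $\overline{\cQ}_{\mathfrak m}$ has depth at least $d-1$.

Let $q$ be the lowest degree with $H^q(\overline{\cQ})\neq0$, if there is one, and let $\mathfrak{p}$ be an associated prime of this module. It is homogeneous, so $\mathfrak{p}\subset\mathfrak{m}$, and $\overline{\cQ}_{\mathfrak p}$ has depth $q$. Local duality gives the standard inequality
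$$d-1\leq\mathrm{depth}\,\overline{\cQ}_{\mathfrak m}\leq\mathrm{depth}\,\overline{\cQ}_{\mathfrak p}+\dim(A/\mathfrak{p})_{\mathfrak m}=q+\dim(A/\mathfrak{p})_{\mathfrak m}.$$
By Lemma \ref{dimension} the last dimension is at most $d-1$. So $q\geq0$, and every associated prime of $H^0(\overline{\cQ})$ has dimension $d-1$ at $\mathfrak{m}$. In (b), $\beta$ lies in such a prime. Lemma \ref{dimension} with $V=\{\beta=0\}$ then shows that $\beta$ vanishes on $\lambda\cdot s=0$. This proves (b) and the first half of (a).

Let $F_p\cQ$ be the subcomplex of elements of weight at most $p$. This filtration is exhaustive, with associated graded $\overline{\cQ}$. The \v{C}ech cohomology of each Koszul term of $\cQ$ is a finitely generated graded $A/tA$-module, so it is zero in very negative weights. There are finitely many Koszul terms, so $F_p\cQ$ is acyclic for $p\ll0$. The long exact sequences now show, by induction on $p$, that $H^q(F_p\cQ)=0$ for $q<0$ and that $H^0(F_p\cQ)\to H^0(F_{p+1}\cQ)$ is injective. This proves the rest of (a). In (c), let $p=\deg\beta$. By injectivity $\beta$ is a coboundary in $F_p\cQ_E$, and so its top part is a coboundary in $\overline{\cQ}_E$.
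\end{pf}

\subsection{The Class of the Volume Form.}

\begin{prop}\label{ann}
If $\ell$ is critical, then $\ell$ divides every $\beta\in\CC[s]$ which kills $[1]\in H^0(\cQ_E)$.
\end{prop}
\begin{pf}
We first show that $[1]\neq0$ in $H^0(\overline{\cQ}_E)$. Take $\kappa$ and $y$ as in Definition \ref{critical}, and let $\bar y$ be the image of $y$ in the closed orbit of $U_\kappa$. A monomial $\chi^w$ which is regular on $U_\kappa$ has the value $\chi^w(y)$ at $\bar y$ if $w\in\kappa^\perp$, and $0$ otherwise. The point $\bar y$ lies on $E$, and all $x_i$ vanish there.

Restrict to $U_\kappa$ from a chart containing it, and evaluate the degree $0$ term at $\bar y$, with $\xi=0$ and $s=0$. This sends $1$ to $1$ and kills $\cO_X(-E)$. We claim that it kills coboundaries, that is, the functions $\chi^w\theta_l(W)$ with $\chi^w\in\Gamma(U_\kappa,\cO_X(H_{\{l\}}))$. A term of $W$ with exponent $w'$ contributes only if $w+w'\in\kappa^\perp$. The form $w'$ is nonnegative on $\kappa$, and it is not zero there since $\langle w',\omega\rangle=1$. So a contribution is possible only if $l\leq n$, $b_l$ is a ray of $\kappa$, and $w$ is $-1$ on $b_l$ and $0$ on the other rays. In that case the value is $\chi^w(y)W_{\kappa,l}(y)=0$. This proves the claim.

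Now let $e$ be the number of marked vectors. Subtract the components of $E$ one at a time and apply Lemma \ref{residue}. This shows that $\ell^e$ kills $H^0(\cQ_E)$. Suppose that $\beta[1]=0$ and that $\ell$ does not divide $\beta$. We may assume that $\lambda_1\neq0$. Then $\beta\equiv\beta_0$ modulo $\ell$ for a nonzero $\beta_0\in\CC[s_2,\ldots,s_r]$, and $\beta_0^e$ kills $[1]$. By Proposition \ref{vanishing}(c) and (b), the top part of $\beta_0^e$ is divisible by $\lambda\cdot s$. This is impossible, since it is nonzero and does not involve $s_1$.
\end{pf}

\begin{prop}\label{root}
Suppose that $\ell$ is critical and is not proportional to any $s_j+1$. Then $\ell$ divides every $b\in B_F^J$, where $J=\{j:\lambda_j>0\}$.
\end{prop}
\begin{pf}
Let $R$ be the localization of $\CC[s]$ at the prime $(\ell)$. The elements $s_j-k$, for integers $k\geq-1$, are units in $R$.

We first rewrite the functional equation. Let $M$ be the free $\cO\otimes_\CC R$-module on the monomials $z^h$ with all $h_j\geq-1$. Make it a $\mathcal{D}$-module by letting $\partial_i$ act as $\partial/\partial x_i+\partial W/\partial x_i$. This action commutes with the operators
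\begin{equation}\label{rel}
\nabla_{n+j}(gz^h)=(h_j-s_j)gz^h+f_jgz^{h+e_j}.
\end{equation}
Put $[s_j]_{-1}=(s_j+1)^{-1}$ and $[s_j]_{k+1}=(s_j-k)[s_j]_k$, so that $[s_j]_0=1$. The map
$$\Psi:M\longrightarrow\cO[(f_1\cdots f_r)^{-1}]\otimes_\CC R\cdot f^s,\qquad gz^h\longmapsto g\prod_j[s_j]_{h_j}\cdot f^{s-h}$$
is $\mathcal{D}$-linear and kills the elements (\ref{rel}). Modulo these elements, every element of $M$ is congruent to a single term $gz^h$, and $\Psi$ is injective on such terms. So $\ker\Psi=\sum_j\nabla_{n+j}M$.

Let $bf^s=\sum_{j\in J}P_jf_jf^s$ with $P_j\in\mathcal{D}[s]$. Then $b-\sum_{j\in J}(s_j+1)P_jz_j^{-1}$ lies in $\ker\Psi$. Write each $P_j$ with the derivatives on the left. For $g\in M[\xi]$ we have $\partial_ig+\xi_ig=\nabla_i(g/x_i)$. So we can replace each $\partial_i$ by $-\xi_i$, and we obtain $g_j\in\cO[\xi,s]$ with
\begin{equation}\label{exact}
b-\sum_{j\in J}g_jz_j^{-1}\ \in\ \sum_{i=1}^n\nabla_i\big(x_i^{-1}M[\xi]\big)+\sum_{j=1}^r\nabla_{n+j}M[\xi].
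\end{equation}

Let $D'$ be the sum of the horizontal $D_\rho$, and put
$$\cC^*(G)=\bigcup_{k\geq0}\cC(G+kD')\otimes_{\CC[s]}R.$$
For a horizontal $(a,m)$ we have $m\neq0$ and $|m|=0$. So $m\cdot s+c$ is a unit in $R$ for every constant $c$. By Lemma \ref{residue}, $\cC(G)\otimes R\to\cC^*(G)$ is a quasi-isomorphism for every $G$. By Proposition \ref{vanishing}(a), applied to the $\cQ_k$, the maps
$$H^0(\cC^*(0))\longrightarrow H^0(\cC^*(kY)),\qquad k\geq0,$$
are therefore injective.

The function $z_j^{-1}$ has order $0$ along the $H_i$. Along a vertical $D_\rho$ with $\rho=(a,m)$ it has order $m_j$. This is nonnegative by Lemma \ref{rays}, and positive if $\rho$ is marked and $j\in J$. So $g_jz_j^{-1}$ lies in $\cC^*(-E)$ for $j\in J$. The left side of (\ref{exact}) is a coboundary in $\cC^*(kY)$ for large $k$, and hence in $\cC^*(0)$. It follows that $b[1]=0$ in
$$H^0\big(\cC^*(0)/\cC^*(-E)\big)=H^0(\cQ_E)\otimes_{\CC[s]}R.$$
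So $cb$ kills $[1]\in H^0(\cQ_E)$ for some polynomial $c$ not divisible by $\ell$. By Proposition \ref{ann}, $\ell$ divides $b$.
\end{pf}

\begin{lem}\label{trivial}
If some candidate is proportional to $s_j+1$, then $s_j+1$ divides every element of $B_F^{\{j\}}$.
\end{lem}
\begin{pf}
It is enough to find an irreducible $g\in\cO$ which divides $f_j$ exactly once and divides no other $f_k$. Indeed, put $s_j=-1$ in $bf^s=Pf_jf^s$. At a general point of $g=0$ the right side is holomorphic, while the left side has a pole unless $b$ vanishes on $s_j=-1$.

Suppose that $f_j$ is not a monomial times a unit. Let $g$ be an irreducible factor which does not divide $x_1\cdots x_n$. Choose an arc through $0$ in $\{g=0\}$ whose coordinates have finite orders $a_i$. If $g$ divides $f_k$, then $f_{k,a}$ vanishes at the vector of leading coefficients of the arc. By nondegeneracy, the differentials of all such $f_k$ are linearly independent at the generic point of the arc. There they are all multiples of $dg$. So $g$ has the required property.

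Suppose that $f_j$ is a monomial times a unit. Then the candidate comes from a ray $a$ of $\Delta$ with $N(a)=|a|e_j$. The $N_k$ with $k\neq j$ are concave and nonnegative, so they vanish on the smallest face of $\RR^n_{\geq0}$ containing $a$. Since $N_j$ is linear, this face is a cone of $\Delta$. So $a=e_i$ for some $i$, and we take $g=x_i$.
\end{pf}

\subsection*{Proof of Theorem 1.1:}
Use Lemma \ref{standard} to write $Z_F$ as a polynomial divided by factors belonging to the candidates. Let $\ell=\lambda\cdot s+\nu$ be a candidate which does not divide every element of $B_F^J$, where $J=\{j:\lambda_j>0\}$. By Lemma \ref{trivial}, it is not proportional to any $s_j+1$. By Proposition \ref{root}, it is not critical. By Proposition \ref{cancel}, $Z_F$ is regular along $\ell$. By Lemma \ref{remove}, all $\ell$-factors of the denominator cancel against the numerator.

Do this for each such $\ell$ in turn. The remaining factors have the stated property. The remaining numerator is both a Laurent polynomial and a power series in $T$, so it is a polynomial. $\Box$

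\section{Some Explicit Hyperplanes.}

In this section we discuss cases in which the test of Definition \ref{critical} is easy to apply. They give hyperplanes in the zero locus of $B_F$ whether or not these are poles.

\begin{prop}\label{explicit}
Let $a$ be a ray of $\Delta$ with $N(a)\neq0$. Suppose that no variable occurs with exponent exactly $1$ in a monomial of $f_{1,a},\ldots,f_{r,a}$. Then $N(a)\cdot s+|a|$ divides every element of $B_F^J$, where $J=\{j:N_j(a)>0\}$.
\end{prop}
\begin{pf}
Take $\ell=N(a)\cdot s+|a|$. The vector $(a,N(a))$ spans an extremal ray of $C$, and so of $\sigma$, and it is marked. Any maximal cone $\kappa\in\Sigma$ containing it is balanced. A term of $W_{\kappa,i}$ would be a term of some $z_jf_{j,a}$ which is linear in $x_i$. So all $W_{\kappa,i}$ are zero, and $\ell$ is critical. Now apply Proposition \ref{root} or Lemma \ref{trivial}.
\end{pf}

\begin{example}
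For $F=(x^2+y^3,\ x^3+y^2)$, the rays $(3,2)$ and $(2,3)$ give the forms $6s_1+4s_2+5$ and $4s_1+6s_2+5$. Both divide every element of $B_F^{\{1,2\}}$.
\end{example}

\begin{example}
Let $n\geq2$, and let all $f_j$ be homogeneous of degree $e$ and contain all the monomials $x_i^e$. Take $\ell=e|s|+n$. The only vertical vector is $\rho=(\one,e\one)$. Let $w=(\one,c\one)$, where $n-cer=\epsilon_\rho$. For a horizontal $\rho'=(a,m)$ we have $\langle w,\rho'\rangle=|a|>\epsilon_{\rho'}$. So $w\in Q$, and its normal cone $\kappa$ is spanned by $\rho,b_1,\ldots,b_n$. This cone is balanced, since $e\omega=\sum b_i-\rho$.

If $e\geq2$, all $W_{\kappa,i}$ are zero and $\ell$ is critical. If $e=1$ and $f_j=\sum_ic_{ji}x_i$, then $W_{\kappa,i}=x_i\sum_jc_{ji}z_j$. These have a common zero in $\TT$ exactly when the $f_j$ satisfy a linear relation with all coefficients nonzero. Such a relation exists for $(x,x+y,x-y)$ and does not exist for $(x+y,x-y)$; the same holds after a general linear change of coordinates, which puts both tuples in the present setting. This is the phenomenon of the example in the Introduction.
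\end{example}

\section{Application.}

In this section we pass to the topological and $p$-adic zeta functions. Take a log resolution of $f_1\cdots f_r$ with divisors $E_i$. Let $\lambda^{(i)}$ be the vector of orders of the $f_j$ along $E_i$, and let $\nu_i$ be its log discrepancy. Let $E^\circ_I$ be the set of points over $0$ which lie exactly on the $E_i$ with $i\in I$. The local topological zeta function is
$$Z_F^{top}(s)=\sum_I\chi(E_I^\circ)\prod_{i\in I}\frac{1}{\lambda^{(i)}\cdot s+\nu_i}.$$

\begin{cor}
If $F$ is nondegenerate, then the polar locus of $Z_F^{top}$ is contained in the zero locus of $B_F$.
\end{cor}
\begin{pf}
Evaluate the virtual Poincar\'e polynomial so that $\LL$ becomes a real number $q>1$, and put $T_j=q^{-s_j}$. Then $Z_F$ becomes a meromorphic function $Z_q(s)$. The change of variables formula, as in [7], gives
$$Z_F(T)=\LL^{-n}\sum_I[E_I^\circ]\prod_{i\in I}\frac{(\LL-1)\LL^{-\nu_i}T^{\lambda^{(i)}}}{1-\LL^{-\nu_i}T^{\lambda^{(i)}}}.$$
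So $Z_q\to Z_F^{top}$ as $q\to1$, locally uniformly outside finitely many hyperplanes. On a bounded set and for $q$ close to $1$, the poles of $Z_q$ lie on the hyperplanes of Theorem \ref{main}. By Cauchy's formula the limit has no pole along any other hyperplane.
\end{pf}

\begin{cor}
Let $F$ be nondegenerate and defined over a number field. For all but finitely many primes $\mathfrak{p}$, the real part of every pole of the meromorphic continuation of
$$\int_{x\equiv0\bmod\mathfrak{p}}|f_1(x)|_{\mathfrak p}^{s_1}\cdots|f_r(x)|_{\mathfrak p}^{s_r}\,dx$$
lies in the zero locus of $B_F$.
\end{cor}
\begin{pf}
For almost all $\mathfrak{p}$, the reduction of $F$ is nondegenerate and has the same monomials. The proof of Lemma \ref{standard} then computes the integral, with each class replaced by its number of points over the residue field $\mathbb{F}_q$ and with $T_j=q^{-s_j}$. After clearing denominators, Theorem \ref{main} is a finite set of identities in the Grothendieck ring. These hold for the numbers of points for almost all $\mathfrak{p}$.
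\end{pf}

\begin{rmk}
By [3], the image of the zero locus of $B_F$ under $s\mapsto e^{2\pi is}$ is the union of the cohomology support loci of rank one local systems on the complement of $f_1\cdots f_r=0$, at the points of this hypersurface near $0$. So the two corollaries also give the multivariable form of the eigenvalue conjecture for nondegenerate tuples.
\end{rmk}

\begin{rmk}
Our results concern the zeta functions at the origin and the location of their poles. We do not compare the order of a pole with its multiplicity in $B_F$.
\end{rmk}

\end{document}
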